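\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}^{2}}
\newcommand{\tg}{\widetilde{g}}
\newcommand{\tmu}{\widetilde{\mu}}

\begin{document}
\title{A lower bound for the Yamabe invariant of $S^{2}\times S^{2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec1}

Most of the positive Yamabe constants that are known exactly come from an argument of Obata \cite{O}. By integrating one divergence identity, he showed that on a closed Einstein manifold every conformal metric of constant scalar curvature is again Einstein. The related lower bound of Ilias \cite{I} says that the Yamabe constant of a closed manifold $(M^{N},g)$ with $Ric\geq N-1$ is at least
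\begin{equation}
N(N-1)|M|^{\frac{2}{N}}.\label{eq1.1}
\end{equation}
Here we show that this bound survives on certain spaces where only a part of the Ricci tensor is positive, and use it to estimate Yamabe invariants.

Assume $N\geq3$ and $(M^{N},g)$ is a Riemannian manifold without boundary, with scalar curvature $R$. We write
\[
E_{g}(u)=\int_{M}\left[\frac{4(N-1)}{N-2}|\nabla u|^{2}+Ru^{2}\right]d\mu,\qquad
Y(M,g)=\inf_{u\in C_{c}^{\infty}(M)\setminus\{0\}}\frac{E_{g}(u)}{|u|_{L^{\frac{2N}{N-2}}(M)}^{2}}.
\]
When $M$ is closed, its Yamabe invariant is $\sigma(M)=\sup_{g}Y(M,g)$. It is at most $\sigma(S^{N})=N(N-1)|S^{N}|^{2/N}$. In dimension four
\[
\sigma(S^{4})=8\sqrt{6}\,\pi=61.56\ldots,\qquad\sigma(\CP)=12\sqrt{2}\,\pi=53.31\ldots,
\]
the second value being due to LeBrun \cite{L1}. Kobayashi \cite{K} proved that
\begin{equation}
\sigma(M_{1}\#M_{2})\geq\min\{\sigma(M_{1}),\sigma(M_{2})\}\label{eq1.2}
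\end{equation}
when the right side is positive. Hence every blow up of $\CP$ has $\sigma\geq\sigma(\CP)$. The only other rational surface is $S^{2}\times S^{2}$. Its Einstein metric gives $\sigma\geq16\pi=50.26\ldots$, and this inequality is strict by \cite{BWZ}. Is it true that $\sigma(S^{2}\times S^{2})\geq\sigma(\CP)$?

LeBrun \cite{L3} has drawn attention to this problem. He related it to the product of two round spheres of curvatures $1$ and $2$, whose normalized total scalar curvature is exactly $12\sqrt{2}\pi$. We answer the question by a different route, and the inequality turns out to be strict.

\begin{theorem}\label{thm1.1}
Assume $M^{4}$ is a smooth $S^{2}$ bundle over a closed surface. Then
\[
\sigma(M)\geq\frac{2}{\sqrt{5}}\,\sigma(S^{4})=55.06\ldots>\sigma(\CP).
\]
In particular this holds for $S^{2}\times S^{2}$ and for $\CP\#\overline{\CP}$.
\end{theorem}

The second example shows that a blow up can increase the Yamabe invariant of a K\"ahler surface, which never happens in nonnegative Kodaira dimension \cite{L2}. Together with (\ref{eq1.2}), the theorem also shows that $\CP$ has the smallest Yamabe invariant among all rational and ruled surfaces.

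Theorem \ref{thm1.1} comes from an estimate on model spaces. Let $S^{m}$ be the unit sphere and let $\mathbb{H}_{c}^{n}$ be the simply connected space form of curvature $-c^{2}$, so that $\mathbb{H}_{0}^{n}=\mathbb{R}^{n}$.

\begin{theorem}\label{thm1.2}
Assume $m,n\geq2$, $N=m+n$ and $0\leq c\leq1$. Then
\[
Y(\mathbb{H}_{c}^{n}\times S^{m})\geq\gamma_{m,n}\,\sigma(S^{N}),
\]
where $\gamma_{m,n}$ is the explicit constant in (\ref{eq4.1}). In particular $\gamma_{2,2}=\frac{2}{\sqrt{5}}$.
\end{theorem}

These constants govern large products, by Akutagawa, Florit and Petean \cite{AFP}, and surgeries, by Ammann, Dahl and Humbert \cite{ADH1,ADH2}. Petean and Ruiz \cite{PR} obtained $Y(\mathbb{R}^{2}\times S^{2})\geq0.68\,\sigma(S^{4})$ by comparing isoperimetric profiles. For $m=n=2$ and all $c$ the bound $38.9$ was deduced in \cite{ADH3}. These numbers lie below $\sigma(\CP)$, and ours lies above it. This allows us to compute the Yamabe invariants of four manifolds with many different fundamental groups (Corollary \ref{cor5.1}). The lower bounds of \cite{ADH3} for simply connected manifolds also improve, from $45.1$ to $64.2$ in dimension five and from $49.9$ to $76.7$ in dimension six (Corollary \ref{cor5.2}).

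We do not obtain the exact constants. It is expected that $Y(\mathbb{R}^{2}\times S^{2})$ is attained by a function on $\mathbb{R}^{2}$, in which case it equals $59.40\ldots$ (see \cite{AFP}). That conjecture is not settled here, and neither is the question whether the product metric mentioned above minimizes in its conformal class.

Our scheme is the one by which Hang, Wang and Yan \cite[Section 3]{HWY} proved the sharp inequality for harmonic extensions on the ball. One passes to a subcritical problem and restricts it to symmetric functions, for which an integral identity acquires a sign and forces the extremal to be constant. Their identity is of Kazdan-Warner type. We use Obata's identity instead, in the subcritical form that goes back to \cite{GS,BV}. The gradient of a symmetric function does not see the Ricci curvature along the orbits, so we may choose a conformal metric which puts all of its negative Ricci curvature there. Symmetrization has been used on these products before, for instance in \cite{AFP,PR,HP}. A conformal change to positive Ricci curvature was used by Petean \cite{P} when the noncompact factor is a line.

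Section \ref{sec2} contains the symmetrization and the construction of the conformal metric. In Section \ref{sec3} we prove the bound (\ref{eq1.1}) for this metric. In Section \ref{sec4} we estimate its volume and obtain Theorem \ref{thm1.2}. The applications to surgery are in Section \ref{sec5}, and Theorem \ref{thm1.1} is proved in the last section.

\section{Some preparations}\label{sec2}

Throughout Sections \ref{sec2}--\ref{sec4} we assume $m,n\geq2$ and $N=m+n$. For $0\leq\kappa\leq1$ we define $p,b\geq0$ and $a>0$ by
\begin{equation}
p=(n-1)(1-\kappa^{2}),\qquad b=\frac{p}{m+p},\qquad\frac{1}{a^{2}}=1+\frac{p(N+m-2)}{m(m-1)}.\label{eq2.1}
\end{equation}
On $M=\mathbb{R}^{n}\times S^{m}$, with points $(x,\theta)$ and $t=|x|$, we consider
\[
g=dt^{2}+\varphi(t)^{2}g_{S^{n-1}}+a^{2}g_{S^{m}},\qquad\varphi(t)=\frac{\sinh\kappa t}{\kappa},
\]
with $\varphi(t)=t$ when $\kappa=0$. Then $(M,a^{-2}g)$ is $\mathbb{H}_{c}^{n}\times S^{m}$ with $c=\kappa a$. The number $c$ depends continuously on $\kappa$ and takes the values $0$ and $1$ at the end points, so every $c\in[0,1]$ occurs. Since $Y$ is scale invariant, it suffices to estimate $Y(M,g)$.

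\subsection{Symmetrization}

We call a function on $M$ radial if it depends only on $t$ and $\theta$. The following reduction is known (cf. \cite{HP}).

\begin{lemma}\label{lem2.1}
The infimum defining $Y(M,g)$ may be taken over radial functions in $C_{c}^{\infty}(M)$.
\end{lemma}

\begin{proof}
For $u\in C_{c}^{\infty}(M)$, let $u^{\ast}(\cdot,\theta)$ be the symmetric decreasing rearrangement of $|u(\cdot,\theta)|$ on $\mathbb{H}_{\kappa}^{n}$. We use the standard properties of this operation, see \cite{B}. It preserves all $L^{q}$ norms, and by the P\'olya-Szeg\H{o} inequality it does not increase $\int|\nabla_{x}u|^{2}d\mu$.

Rearrangement is also a contraction in $L^{2}(\mathbb{H}_{\kappa}^{n})$. If $\phi_{s}$ is the flow of a rotation field $K=\theta_{i}\partial_{j}-\theta_{j}\partial_{i}$ of $S^{m}$, this gives
\[
|u^{\ast}\circ\phi_{s}-u^{\ast}|_{L^{2}(M)}\leq|u\circ\phi_{s}-u|_{L^{2}(M)}\leq|s|\,|Ku|_{L^{2}(M)}.
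\]
Hence $|Ku^{\ast}|_{L^{2}}\leq|Ku|_{L^{2}}$. Summing the squares over $i<j$, we see that $\int|\nabla_{\theta}u|^{2}d\mu$ does not increase either. The scalar curvature of $g$ is constant, so $E_{g}(u^{\ast})\leq E_{g}(u)$. Finally $u^{\ast}$ is a radial $H^{1}$ function with compact support, and can be approximated in $H^{1}$ by smooth ones.
\end{proof}

\subsection{A conformal metric}

Let
\begin{equation}
V=\cosh t-b,\qquad\tg=(1-b^{2})V^{-2}g.\label{eq2.2}
\end{equation}
The function $V$ is smooth and positive on $M$. When $\kappa=1$ we have $b=0$ and $a=1$, and $\tg$ is the round metric on $S^{N}\setminus S^{n-1}$.

We will need an elementary inequality. The function $s\coth s=1+\sum_{j\geq1}\frac{2s^{2}}{s^{2}+j^{2}\pi^{2}}$ is concave as a function of $s^{2}$. Hence $\kappa t\coth\kappa t\geq\kappa^{2}t\coth t+1-\kappa^{2}$, that is,
\begin{equation}
\frac{\varphi'}{\varphi}\geq\kappa^{2}\coth t+\frac{1-\kappa^{2}}{t}.\label{eq2.3}
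\end{equation}

\begin{lemma}\label{lem2.2}
The scalar curvature of $\tg$ satisfies $\widetilde{R}\geq N(N-1)$. If $\xi$ lies in the span of $\partial_{t}$ and $TS^{m}$, then
\[
\widetilde{Ric}(\xi,\xi)\geq(N-1)\,\tg(\xi,\xi).
\]
\end{lemma}

\begin{proof}
By (\ref{eq2.3}) and $\sinh t\geq t$,
\[
D=(n-1)\left[\frac{\varphi'}{\varphi}\sinh t-\kappa^{2}\cosh t-(1-\kappa^{2})\right]\geq0.
\]
It follows from (\ref{eq2.1}) that $(n-1)\kappa^{2}=n-1-p$ and $p(1-b)=mb$. Therefore
\begin{gather*}
V''=V+b,\qquad|\nabla V|^{2}=V^{2}+2bV-(1-b^{2}),\\
\Delta V=\cosh t+(n-1)\frac{\varphi'}{\varphi}\sinh t=(n-p)V+Nb+D.
\end{gather*}
The Ricci tensor of $\tg$ is
\[
\widetilde{Ric}=Ric+(N-2)\frac{\nabla^{2}V}{V}+\left(\frac{\Delta V}{V}-(N-1)\frac{|\nabla V|^{2}}{V^{2}}\right)g.
\]
It has no mixed components between $\partial_{t}$ and $TS^{m}$. In the direction $\partial_{t}$ we get
\begin{align*}
V^{2}\widetilde{Ric}(\partial_{t},\partial_{t})&=-(n-1-p)V^{2}+(N-2)VV''+V\Delta V-(N-1)|\nabla V|^{2}\\
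&=(N-1)(1-b^{2})+VD.
\end{align*}
If $e\in TS^{m}$ is a $g$ unit vector, then
\begin{align*}
V^{2}\widetilde{Ric}(e,e)&=\frac{m-1}{a^{2}}V^{2}+V\Delta V-(N-1)|\nabla V|^{2}\\
&=(N-1)(1-b^{2})+(N-2)V\left(\frac{p}{m}V-b\right)+VD,
\end{align*}
and $\frac{p}{m}V-b=\frac{p}{m}(\cosh t-1)\geq0$. This proves the bound on the Ricci tensor.

The scalar curvature of $g$ is
\[
R=\frac{m(m-1)}{a^{2}}-n(n-1)\kappa^{2}=(N-1)(m-n+2p).
\]
Hence
\begin{align*}
(1-b^{2})\widetilde{R}&=RV^{2}+2(N-1)V\Delta V-N(N-1)|\nabla V|^{2}\\
&=N(N-1)(1-b^{2})+2(N-1)VD,
\end{align*}
which finishes the proof.
\end{proof}

\begin{remark}
There is no such bound in the remaining directions. For $m=n=2$ and $\kappa=0$, the Ricci curvature of $\tg$ along the circles $S^{n-1}$ equals
\[
3+\frac{9}{8}V\left[3\left(\frac{\sinh t}{t}-1\right)-2(\cosh t-1)\right],
\]
which tends to $-\infty$ as $t\rightarrow\infty$.
\end{remark}

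\section{A Sobolev inequality for radial functions}\label{sec3}

Let $\tmu$ be the measure of $\tg$. In this section we show that the bound (\ref{eq1.1}) holds for $\tg$.

\begin{theorem}\label{thm3.1}
For every radial $f\in C_{c}^{\infty}(M)$,
\begin{equation}
\int_{M}\left[\frac{4(N-1)}{N-2}|\nabla f|_{\tg}^{2}+N(N-1)f^{2}\right]d\tmu\geq N(N-1)\,\tmu(M)^{\frac{2}{N}}\,|f|_{L^{\frac{2N}{N-2}}(\tmu)}^{2}.\label{eq3.1}
\end{equation}
\end{theorem}

\begin{corollary}\label{cor3.1}
$Y(M,g)\geq N(N-1)\,\tmu(M)^{2/N}$.
\end{corollary}

\begin{proof}
Write $\tg=\rho^{\frac{4}{N-2}}g$. If $u$ is radial, so is $f=u/\rho$. We have $E_{g}(u)=E_{\tg}(f)$, and the critical norms of $u$ and $f$ agree. Since $\widetilde{R}\geq N(N-1)$, the claim follows from (\ref{eq3.1}) and Lemma \ref{lem2.1}.
\end{proof}

The metric $\tg$ is incomplete, so we need some information at $t=\infty$. Let
\[
\omega(t)=V^{2-N}\varphi^{n-1},\qquad\eta(t)=-\frac{\omega'}{\omega}=(N-2)\frac{\sinh t}{V}-(n-1)\frac{\varphi'}{\varphi}.
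\]
As $t\rightarrow\infty$, $\eta$ tends to $\eta_{\infty}=m-1+(n-1)(1-\kappa)$. Since $1-\kappa\leq1-\kappa^{2}$, it follows from (\ref{eq2.1}) that
\begin{equation}
\eta_{\infty}\geq1,\qquad\frac{m}{a^{2}}\geq m+p\geq1+\eta_{\infty}.\label{eq3.2}
\end{equation}
Hence we may fix $T\geq2$ such that
\begin{equation}
\eta\geq\frac{3}{4}\quad\text{and}\quad\frac{9}{16}+\frac{3}{4}\eta-\frac{m}{a^{2}}\leq-\frac{1}{4}\qquad\text{for }t\geq T.\label{eq3.3}
\end{equation}
In particular $\omega\leq Ce^{-3t/4}$ and $\tmu(M)<\infty$. Here and below $C$ denotes a constant independent of $t$, which may change from line to line.

Let $\mathcal{H}$ be the completion of the radial functions in $C_{c}^{\infty}(M)$ under the norm $|f|_{\mathcal{H}}^{2}=\int_{M}(|\nabla f|_{\tg}^{2}+f^{2})\,d\tmu$.

\begin{lemma}\label{lem3.1}
The space $\mathcal{H}$ contains the constants. It embeds continuously in $L^{\frac{2N}{N-2}}(\tmu)$, and compactly in $L^{q}(\tmu)$ for $1\leq q<\frac{2N}{N-2}$.
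\end{lemma}

\begin{proof}
The squared norm is comparable to $\int_{M}(|\nabla f|_{g}^{2}V^{2-N}+f^{2}V^{-N})\,d\mu$. Because $\omega$ is integrable, cutoff functions on the intervals $j\leq t\leq j+1$ converge to $1$ in this norm.

If $f$ has compact support in $\{t>T\}$, then for each $\theta$,
\[
\frac{3}{4}\int f^{2}\omega\,dt\leq-\int f^{2}\omega'\,dt=2\int ff_{t}\,\omega\,dt,
\]
so that $\int f^{2}\omega\,dt\leq8\int f_{t}^{2}\omega\,dt$. Using a fixed cutoff function, we get $\int_{M}f^{2}V^{2-N}d\mu\leq C|f|_{\mathcal{H}}^{2}$ for every radial $f\in C_{c}^{\infty}(M)$. Since $|\nabla V|_{g}\leq CV$, the function $u=V^{1-N/2}f$ satisfies $|u|_{H^{1}(M,g)}\leq C|f|_{\mathcal{H}}$. The Sobolev inequality on the homogeneous space $(M,g)$ now gives the continuous embedding. Compactness follows from Rellich's theorem and H\"older's inequality, as $\tmu(\{t>j\})\rightarrow0$.
\end{proof}

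\begin{lemma}\label{lem3.2}
Assume $2<q<\frac{2N}{N-2}$ and $\lambda,\Lambda>0$. Let $f\in\mathcal{H}$ be a nonnegative weak solution of
\begin{equation}
-\Delta_{\tg}f+\lambda f=\Lambda f^{q-1}\label{eq3.4}
\end{equation}
which is not identically zero. Then $f$ is smooth and positive, and there is a constant $f_{\infty}>0$ such that
\[
|f-f_{\infty}|+|\nabla f|_{g}+|\nabla_{g}^{2}f|_{g}\leq Ce^{-\frac{3t}{4}}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem3.1}, $f^{q-2}\in L^{r}(\tmu)$ for some $r>\frac{N}{2}$. Moser's iteration, with the test functions $f\min\{f,j\}^{2s}\in\mathcal{H}$ and the Sobolev inequality of Lemma \ref{lem3.1}, shows that $f$ is bounded. By interior regularity and the strong maximum principle, $f$ is smooth and positive.

For $t>0$ the equation reads
\begin{equation}
f_{tt}-\eta f_{t}+a^{-2}\Delta_{S^{m}}f=F,\qquad F=(1-b^{2})V^{-2}(\lambda f-\Lambda f^{q-1}).\label{eq3.5}
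\end{equation}
We have $|F|\leq Ce^{-2t}f$. Interior estimates on the cylinders $[t-1,t+1]\times S^{m}$ show that $\nabla f$ is bounded. Hence $|\nabla F|\leq Ce^{-2t}$ as well.

Let $\overline{f}(t)$ and $\overline{F}(t)$ be the averages over $S^{m}$. Then $(\omega\overline{f}')'=\omega\overline{F}$ and $\omega\overline{f}'\rightarrow0$. Since $\omega$ is decreasing for $t\geq T$,
\[
|\overline{f}'(t)|\leq\frac{1}{\omega(t)}\int_{t}^{\infty}\omega|\overline{F}|\,ds\leq Ce^{-2t}\sup_{s\geq t}\overline{f}(s).
\]
Thus $\overline{f}$ has a limit $f_{\infty}\geq0$, and
\[
\sup_{s\geq t}|\overline{f}(s)-f_{\infty}|\leq Ce^{-2t}\sup_{s\geq t}\overline{f}(s).
\]
If $f_{\infty}=0$, this would force $\overline{f}=0$ for large $t$. Hence $f_{\infty}>0$.

Next let $\zeta(t)=|f(t,\cdot)-\overline{f}(t)|_{L^{2}(S^{m})}$. Multiply (\ref{eq3.5}) by $f-\overline{f}$, integrate over $S^{m}$, and use that the first nonzero eigenvalue of $S^{m}$ is $m$. Wherever $\zeta>0$ we get
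\[
\mathcal{L}\zeta:=\zeta''-\eta\zeta'-\frac{m}{a^{2}}\zeta\geq-Ce^{-2t}.
\]
By (\ref{eq3.3}), $\mathcal{L}e^{-3t/4}\leq-\frac{1}{4}e^{-3t/4}$ and $\mathcal{L}t<0$ for $t\geq T$. So for a large fixed $A$ and every $\varepsilon>0$, the function $\zeta-Ae^{-3t/4}-\varepsilon t$ has no positive maximum on $[T,\infty)$. It tends to $-\infty$ because $\zeta$ is bounded, and therefore it is nonpositive. Letting $\varepsilon\rightarrow0$ we obtain $\zeta\leq Ae^{-3t/4}$.

We have shown that the $L^{2}$ norm of $f-f_{\infty}$ on $[t-1,t+1]\times S^{m}$ is at most $Ce^{-3t/4}$. The lemma follows from the interior Schauder estimates, applied to $f-f_{\infty}$ in (\ref{eq3.5}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3.1}]
For a real number $\ell>N$, let
\[
q=\frac{2\ell}{\ell-2},\qquad\lambda=\frac{\ell(\ell-2)(N-1)}{4(\ell-1)},
\]
and consider the subcritical problem
\begin{equation}
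\Lambda=\inf\left\{\int_{M}\left(|\nabla f|_{\tg}^{2}+\lambda f^{2}\right)d\tmu:f\in\mathcal{H},\ |f|_{L^{q}(\tmu)}=1\right\}.\label{eq3.6}
\end{equation}
By Lemma \ref{lem3.1}, $\Lambda$ is positive and is achieved by some $f\geq0$. This $f$ satisfies (\ref{eq3.4}) against radial test functions, and hence against all test functions by averaging over $O(n)$. So Lemma \ref{lem3.2} applies. We claim that $f$ is constant.

In the following calculation all derivatives and norms refer to $\tg$. The function $v=f^{-\frac{2}{\ell-2}}$ satisfies
\[
2v\Delta v-\ell|\nabla v|^{2}+\frac{\ell(N-1)}{\ell-1}v^{2}=\frac{4\Lambda}{\ell-2}.
\]
Let $W=\nabla^{2}v(\nabla v,\cdot)-\frac{\Delta v}{\ell}\nabla v$. Differentiating the equation gives
\[
\nabla\Delta v=\frac{\ell}{v}W-\frac{\ell(N-1)}{\ell-1}\nabla v.
\]
By Bochner's formula,
\[
\operatorname{div}W=|\nabla^{2}v|^{2}-\frac{(\Delta v)^{2}}{\ell}+\widetilde{Ric}(\nabla v,\nabla v)+\frac{\ell-1}{\ell}\langle\nabla\Delta v,\nabla v\rangle.
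\]
Combining the two, we find
\[
\operatorname{div}(v^{1-\ell}W)=v^{1-\ell}\left[|\nabla^{2}v|^{2}-\frac{(\Delta v)^{2}}{\ell}+\widetilde{Ric}(\nabla v,\nabla v)-(N-1)|\nabla v|^{2}\right].
\]
Since $v$ is radial, $\nabla v$ lies in the span of $\partial_{t}$ and $TS^{m}$. By Lemma \ref{lem2.2} and $(\Delta v)^{2}\leq N|\nabla^{2}v|^{2}$,
\begin{equation}
\operatorname{div}(v^{1-\ell}W)\geq\left(1-\frac{N}{\ell}\right)v^{1-\ell}|\nabla^{2}v|^{2}.\label{eq3.7}
\end{equation}

We integrate (\ref{eq3.7}) over $\{t\leq s\}$. By Lemma \ref{lem3.2}, $v$ is bounded above and away from zero. The Christoffel symbols of $\tg$ and $g$ differ by a tensor which is bounded with respect to $g$. Hence the same lemma gives
\[
|\nabla v|\leq CVe^{-3t/4},\qquad|\nabla^{2}v|\leq CV^{2}e^{-3t/4}.
\]
The hypersurface $\{t=s\}$ has area $C\omega/V$. So the boundary term is at most
\[
CV(s)^{2}\,\omega(s)\,e^{-3s/2}\leq Ce^{-s/4}.
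\]
Letting $s\rightarrow\infty$ we get $\nabla^{2}v=0$, so that $|\nabla v|$ is constant. Because $v$ is radial, $\nabla v$ vanishes at a maximum point of its restriction to $\{0\}\times S^{m}$. This proves the claim.

It follows that $\Lambda=\lambda\,\tmu(M)^{2/\ell}$. In other words, for every $f\in\mathcal{H}$,
\[
\int_{M}\left(|\nabla f|_{\tg}^{2}+\lambda f^{2}\right)d\tmu\geq\lambda\,\tmu(M)^{\frac{2}{\ell}}\,|f|_{L^{q}(\tmu)}^{2}.
\]
As $\ell\rightarrow N$ we have $q\rightarrow\frac{2N}{N-2}$ and $\lambda\rightarrow\frac{N(N-2)}{4}$, and we obtain (\ref{eq3.1}).
\end{proof}

\section{An estimate of the volume}\label{sec4}

Let
\[
\delta_{0}=\frac{m}{N-1},\qquad\tau=\frac{\Gamma(\frac{m}{2})\,\Gamma(\frac{N+1}{2})}{\Gamma(\frac{m+1}{2})\,\Gamma(\frac{N}{2})}-1,
\]
and define
\begin{equation}
\gamma_{m,n}=\frac{N}{N-1}\left(\frac{m-1}{m}\right)^{\frac{m}{N}}\left(\frac{2+\delta_{0}\tau}{2+\tau}\right)^{\frac{n-2}{N}}\left(1+\frac{\delta_{0}\tau}{3}\right)^{-\frac{2(n-1)}{N}}.\label{eq4.1}
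\end{equation}
For $m=n=2$ we have $\delta_{0}=\frac{2}{3}$ and $\tau=\frac{1}{2}$, so that $\gamma_{2,2}^{2}=\frac{16}{9}\cdot\frac{1}{2}\cdot\frac{9}{10}=\frac{4}{5}$.

\begin{proposition}\label{prop4.1}
For every $\kappa\in[0,1]$ we have $\tmu(M)\geq\gamma_{m,n}^{N/2}\,|S^{N}|$.
\end{proposition}

\begin{proof}
Let
\[
J=\int_{0}^{\infty}\frac{\varphi^{n-1}}{V^{N}}\,dt,\qquad J_{0}=\int_{0}^{\infty}\frac{\sinh^{n-1}t}{\cosh^{N}t}\,dt=\frac{1}{2}B\left(\frac{n}{2},\frac{m+1}{2}\right).
\]
Since $|S^{N}|=|S^{n-1}|\,|S^{m}|\,J_{0}$, we have
\[
\frac{\tmu(M)}{|S^{N}|}=(1-b^{2})^{\frac{N}{2}}a^{m}\frac{J}{J_{0}}.
\]
Integration of (\ref{eq2.3}) gives $\varphi\geq t^{1-\kappa^{2}}(\sinh t)^{\kappa^{2}}$. A comparison of power series gives $\frac{\sinh t}{t}\leq1+\frac{\cosh t-1}{3}$. Hence
\[
\varphi^{n-1}\geq\sinh^{n-1}t\left(1+\frac{\cosh t-1}{3}\right)^{-p}.
\]
Let $\delta=1-b=\frac{m}{m+p}$ and substitute $\cosh t=1+\delta y$. We get
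\[
\frac{J}{J_{0}}\geq\delta^{\frac{n}{2}-N}\int_{0}^{\infty}\psi_{p}\,d\nu,
\]
where
\[
\psi_{p}(y)=\left(\frac{2+\delta y}{2+y}\right)^{\frac{n-2}{2}}\left(1+\frac{\delta y}{3}\right)^{-p},\qquad d\nu=\frac{[y(2+y)]^{\frac{n-2}{2}}}{J_{0}\,(1+y)^{N}}\,dy.
\]
Here $\nu$ is a probability measure, and
\[
\int_{0}^{\infty}(1+y)\,d\nu=\frac{B(\frac{n}{2},\frac{m}{2})}{B(\frac{n}{2},\frac{m+1}{2})}=1+\tau.
\]
Since $\delta\leq1$, both factors of $\psi_{p}$ are logarithmically convex in $y$. By Jensen's inequality, $\int\psi_{p}\,d\nu\geq\psi_{p}(\tau)$.

Both factors of $\psi_{p}(\tau)$ are nonincreasing in $p$. For the first this holds because $\delta$ decreases. For the second it holds because $p\log(1+\frac{k}{m+p})$ increases for every $k>0$, as one sees from $\log(1+s)\geq\frac{s}{1+s}$. When $p=n-1$ we have $\delta=\delta_{0}$. Therefore
\begin{equation}
\frac{\tmu(M)}{|S^{N}|}\geq(1+b)^{\frac{N}{2}}\left(\frac{a^{2}}{\delta}\right)^{\frac{m}{2}}\left(\frac{2+\delta_{0}\tau}{2+\tau}\right)^{\frac{n-2}{2}}\left(1+\frac{\delta_{0}\tau}{3}\right)^{1-n}.\label{eq4.2}
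\end{equation}

It remains to estimate the first two factors. Let $Z=\frac{m}{a^{2}}=m+\frac{p(N+m-2)}{m-1}$. Then
\[
(1+b)\left(\frac{a^{2}}{\delta}\right)^{\frac{m}{N}}=\frac{m+2p}{(m+p)^{\frac{n}{N}}Z^{\frac{m}{N}}}.
\]
By the inequality of arithmetic and geometric means,
\[
m+2p=\frac{n}{N}\cdot\frac{N(m+p)}{N-1}+\frac{m}{N}\cdot\frac{N(m-1)Z}{m(N-1)}\geq\frac{N}{N-1}\left(\frac{m-1}{m}\right)^{\frac{m}{N}}(m+p)^{\frac{n}{N}}Z^{\frac{m}{N}}.
\]
Inserting this in (\ref{eq4.2}) proves the proposition.
\end{proof}

Theorem \ref{thm1.2} follows from Corollary \ref{cor3.1} and Proposition \ref{prop4.1}. In low dimensions the values, rounded down, are
\begin{equation}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccc}
(m,n)&(2,2)&(3,2)&(2,3)&(4,2)&(3,3)&(2,4)\\ \hline
\tau&\frac{1}{2}&\frac{1}{3}&\frac{16}{3\pi}-1&\frac{1}{4}&\frac{15\pi}{32}-1&\frac{7}{8}\\
\gamma_{m,n}\,\sigma(S^{N})&55.0&74.9&66.6&93.3&87.6&76.7
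\end{array}
\label{eq4.3}
\end{equation}
For comparison, $\sigma(S^{5})=78.99\ldots$ and $\sigma(S^{6})=96.29\ldots$.

\section{Surgeries}\label{sec5}

We use the following theorem of Ammann, Dahl and Humbert (\cite{ADH1,ADH2}, see also \cite{ADH3}). Assume $4\leq N\leq6$, and $M'$ is obtained from a closed $N$ manifold $M$ by a surgery of dimension $k$ with $1\leq k\leq N-3$. Then
\begin{equation}
\sigma(M')\geq\min\left\{\sigma(M),\ \inf_{0\leq c\leq1}Y(\mathbb{H}_{c}^{k+1}\times S^{N-k-1})\right\}.\label{eq5.1}
\end{equation}
For $k=0$ one has $\sigma(M')\geq\sigma(M)$.

\begin{corollary}\label{cor5.1}
Assume $G=\langle x_{1},\dots,x_{j}\mid r_{1},\dots,r_{l}\rangle$ is a finitely presented group. Let $X$ be obtained from the connected sum of $j$ copies of $S^{1}\times S^{3}$ by surgeries along disjoint circles representing the relators, so that $\pi_{1}(X)=G$. Then
\[
\sigma(X)\geq\frac{2}{\sqrt{5}}\,\sigma(S^{4}).
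\]
If moreover the images of the relators in $\mathbb{Z}^{j}$ are linearly independent, then
\[
\sigma(\CP\#X)=12\sqrt{2}\,\pi.
\]
\end{corollary}

The second statement applies for example to all finite cyclic groups and all knot groups. When $l=0$ it is due to Gursky and LeBrun \cite{GL}.

\begin{proof}
The connected sum is obtained from $S^{4}$ by surgeries of dimension $0$. So the first statement follows from (\ref{eq5.1}) and Theorem \ref{thm1.2}. Since $\frac{2}{\sqrt{5}}\sigma(S^{4})>\sigma(\CP)$, (\ref{eq1.2}) gives $\sigma(\CP\#X)\geq12\sqrt{2}\pi$.

If the relators are independent, then $b_{1}(X)=j-l$. As $\chi(X)=2-2j+2l$, we get $b_{2}(X)=0$. Now we use the following estimate from \cite{GL}. If a closed oriented four manifold has positive definite intersection form, and carries a spin$^{c}$ structure for which $c_{1}^{2}$ exceeds the signature, then its Yamabe invariant is at most $4\pi\sqrt{2c_{1}^{2}}$. The manifold $\CP\#X$ has intersection form $\langle1\rangle$. The canonical spin$^{c}$ structure of $\CP$ and any spin$^{c}$ structure of $X$ give one with $c_{1}^{2}=9$. Hence $\sigma(\CP\#X)\leq12\sqrt{2}\pi$.
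\end{proof}

\begin{corollary}\label{cor5.2}
Assume $M$ is closed and simply connected. If $\dim M=5$, then $\sigma(M)>64.2$, and $\sigma(M)>66.6$ when $M$ is spin. If $\dim M=6$, then $\sigma(M)>76.7$.
\end{corollary}

\begin{proof}
We argue as in \cite{ADH3}, with the constants (\ref{eq4.3}). By the bordism argument of Gromov and Lawson \cite{GrL}, a spin $M$ can be obtained by surgeries of codimension at least three from any manifold spin bordant to it. A nonspin $M$ can be obtained in this way from any manifold oriented bordant to it.

The groups $\Omega_{5}^{Spin}$, $\Omega_{6}^{Spin}$ and $\Omega_{6}^{SO}$ vanish, so in these cases we start from the sphere. The group $\Omega_{5}^{SO}=\mathbb{Z}_{2}$ is generated by $SU(3)/SO(3)$. The symmetric metric on this space is Einstein, so by \cite{O} its Yamabe constant is $30(\sqrt{3}\pi^{3}/8)^{2/5}=64.25\ldots$. The corollary now follows from (\ref{eq5.1}) and Theorem \ref{thm1.2}.
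\end{proof}

\section{Proof of Theorem \ref{thm1.1}}\label{sec6}

Let $\pi:M\rightarrow\Sigma$ be an $S^{2}$ bundle over a closed surface. We show that $\sigma(M)\geq Y_{0}:=Y(\mathbb{R}^{2}\times S^{2})$. For product bundles this is contained in \cite{AFP}.

By Smale's theorem \cite{S} the structure group reduces to $O(3)$. Fix an $O(3)$ connection and a metric $h$ on $\Sigma$. For $L>1$, let $g_{L}$ be the metric which is the unit round metric on the fibers and the lift of $L^{2}h$ on the horizontal spaces. By O'Neill's formula its scalar curvature is $2+O(L^{-2})$.

Given a small $\varepsilon>0$, cover $\Sigma$ by finitely many coordinate disks $U_{i}$ such that the bundle is trivial near $\overline{U}_{i}$ and $h$ lies between $1-\varepsilon$ and $1+\varepsilon$ times the Euclidean metric on $U_{i}$. After the coordinates are multiplied by $L$, the connection coefficients are $O(L^{-1})$. Hence for large $L$, the metric $g_{L}$ on $\pi^{-1}(U_{i})$ lies between $1-2\varepsilon$ and $1+2\varepsilon$ times the metric of $\mathbb{R}^{2}\times S^{2}$. It follows that, with an absolute constant $C$,
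\[
E_{g_{L}}(w)\geq(1-C\varepsilon)\,Y_{0}\,|w|_{L^{4}(M,g_{L})}^{2}\qquad\text{for }w\in C_{c}^{\infty}(\pi^{-1}(U_{i})).
\]

Choose $\chi_{i}\in C_{c}^{\infty}(U_{i})$ with $\sum\chi_{i}^{2}=1$ and pull them back to $M$. Then $|\nabla\chi_{i}|_{g_{L}}=O(L^{-1})$. For $u\in C^{\infty}(M)$ and large $L$ we have
\[
\sum_{i}E_{g_{L}}(\chi_{i}u)=E_{g_{L}}(u)+6\int_{M}u^{2}\sum_{i}|\nabla\chi_{i}|^{2}\,d\mu\leq(1+\varepsilon)E_{g_{L}}(u).
\]
On the other hand,
\[
\sum_{i}|\chi_{i}u|_{L^{4}}^{2}=\sum_{i}|\chi_{i}^{2}u^{2}|_{L^{2}}\geq|u^{2}|_{L^{2}}=|u|_{L^{4}}^{2}.
\]
Therefore $Y(M,g_{L})\geq\frac{1-C\varepsilon}{1+\varepsilon}Y_{0}$. Letting $\varepsilon\rightarrow0$ and using Theorem \ref{thm1.2}, we obtain
\[
\sigma(M)\geq Y_{0}\geq\frac{2}{\sqrt{5}}\,\sigma(S^{4})>\frac{\sqrt{3}}{2}\,\sigma(S^{4})=\sigma(\CP).
\]
Finally, $S^{2}\times S^{2}$ and $\CP\#\overline{\CP}$ are the two $S^{2}$ bundles over $S^{2}$. \qed

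\end{document}
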